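\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Large gap asymptotics of the free Fermi gas in general domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
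The free Fermi gas is the determinantal point process in $\R^d$ whose kernel is the Fourier projection onto a Fermi sea. It is the $d$-dimensional analogue of the sine process. For every convex Fermi sea and every bounded Lipschitz domain $\Lambda$, we prove that $r\Lambda$ is empty with probability $\exp(-(\kappa+o(1))r^{d+1})$, and we identify $\kappa$ through an obstacle problem for the complex Monge--Amp\`ere operator. For a spherical Fermi sea we prove a sharp isoperimetric inequality: among domains of given volume, balls are the only maximizers of $\kappa$. The starting point is an integral representation for the limiting generating function under exponentially strong piecewise thinning. As applications, we obtain a large deviation principle for the counting function and a Weyl law for the eigenvalues of space--frequency limiting operators that are exponentially close to $0$ or $1$.
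\end{abstract}

\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}
The ground state of a system of non-interacting fermions is a determinantal point process (DPP). In the translation invariant case, the momenta fill a set $\Omega\subset\R^d$, the Fermi sea, and the positions form the DPP $\mathcal X$ with kernel
\begin{equation}
K(x,x')=\frac1{(2\pi)^d}\int_\Omega e^{i\xi\cdot(x-x')}\,d\xi
\end{equation}
and density $\rho=(2\pi)^{-d}|\Omega|$. We assume that $\Omega$ is a convex body, that is, compact and convex with non-empty interior. For $d=1$ we get the sine process. When $\Omega$ is a ball we get the Fermi-sphere process of \cite{TSZ}.

Let $N(A)$ be the number of points of $\mathcal X$ in $A$. Our subject is the gap probability $\mathbb P(N(r\Lambda)=0)$ as $r\to+\infty$. We approach it through the generating function
\begin{equation}\label{eq:F}
F(r,\varphi):=\mathbb E\exp\Big(-2r\sum_{x\in\mathcal X}\varphi(x/r)\Big)=\det\big(I+P_r(e^{-2r\varphi}-1)P_r\big).
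\end{equation}
Here $\varphi$ is real, bounded and compactly supported, and $P_r$ is the orthogonal projection onto the space $PW_r$ of $L^2$ functions with spectrum in $r\Omega$. For $\varphi=\sum_jt_j\chi_{\Lambda_j}$, this is the joint moment generating function of the variables $N(r\Lambda_j)$, evaluated at $u_j=-2rt_j$.

\medskip\noindent{\bf Large gap asymptotics.}
In dimension one the problem is classical. Dyson's formula \cite{Dyson} covers one interval. For several intervals, the leading term was found by Widom \cite{Widom} and the oscillations by Deift, Its and Zhou \cite{DIZ}; see \cite{FK} for the constant term for two intervals.

In higher dimensions, Torquato, Scardicchio and Zachary \cite{TSZ} conjectured a decay of the form $e^{-\kappa r^{d+1}}$ when $\Lambda$ and $\Omega$ are balls. Gouraud, Le Doussal and Schehr \cite{GLS} computed $\kappa$ in this case by decomposing the process into angular momentum sectors; see \cite{DLS} for positive temperature. For two parallel boxes the operator is a tensor product of one-dimensional ones. Both cases rest on separation of variables.

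For general shapes, Sobolev's proof of Widom's trace formula \cite{Sob} describes the eigenvalues of $\chi_\Lambda P_r\chi_\Lambda$ that stay away from $0$ and $1$. The gap probability is governed instead by the eigenvalues that are exponentially close to $1$. Kulikov and Dam Larsen \cite{KL} recently proved eigenvalue estimates that reach the exponential scale, up to multiplicative constants. To our knowledge, even the existence of $\lim r^{-d-1}\log\mathbb P(N(r\Lambda)=0)$ was not known for a general domain in dimension $d\ge2$. We prove that the limit exists, characterize it, and find the extremal shape for the Fermi-sphere process. For the Ginibre process, the corresponding limit is given by logarithmic potential theory \cite{AR}.

\medskip\noindent{\bf Thinning and differential identities.}
Our strategy is taken from Xu's work on the tacnode process \cite{Xu}, and from its predecessors such as \cite{BIP,Charlier}. One thins the process with a separate parameter in each region, expresses the derivative in these parameters through a quantity whose asymptotics can be found, and integrates from the point where the determinant equals $1$. In \cite{Xu} the parameters stay bounded. Here we let them grow linearly in $r$. The integration then reaches the unthinned gap probability at a finite value of the rescaled parameter.

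For $d\ge2$ we have no Riemann--Hilbert problem, and the role of the $g$-function is taken by a plurisubharmonic envelope. Our main external input is a theorem of Berman and Boucksom \cite{BB} on compact complex manifolds, which covers fermions on a torus. In that compact setting, convergence of densities, large deviations and exponentially small eigenvalues are treated in \cite{BBW}, \cite{Berman} and \cite{CM,Finski}, respectively. The new steps here are the passage to infinite volume and the isoperimetric inequality. The former uses multipliers and periodization, in the spirit of Levitan's polynomials. The latter uses a Crofton formula of the kind familiar from Kazarnovskii's work on exponential sums \cite{Kaz}.

\paragraph{Notations.}
\begin{itemize}
\item Points of $\C^d$ are written $z=x+iy$, and psh means plurisubharmonic. We put $dd^c=\frac i\pi\partial\bar\partial$ and $\MA(v)=\frac1{d!}(dd^cv)^d$. For $d=1$ this gives $\MA(v)=\frac1{2\pi}\Delta v$.
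\item We use the Bedford--Taylor theory \cite{BT76,BT82} for continuous psh functions. Mixed Monge--Amp\`ere measures are local, converge weakly under locally uniform convergence of the potentials, and have locally bounded mass when the potentials are locally uniformly bounded.
\item A \emph{Lipschitz set} is a non-empty bounded open set which, near each boundary point, is the region on one side of a Lipschitz graph. It need not be connected.
\item $|A|$ is the Lebesgue measure of $A$, and $\omega_d$ is the volume of the unit ball $B_d\subset\R^d$.
\end{itemize}

\section{Statement of main results}
\subsection{An obstacle problem}
Put
\[
h(z)=h_\Omega(z):=\max_{\xi\in\Omega}(-\xi\cdot y).
\]
A \emph{weight} is a real function $\varphi=\varphi_0+\sum_{j=1}^mt_j\chi_{\Lambda_j}$ on $\R^d$, where $m\ge0$, $\varphi_0$ is bounded and uniformly continuous, and the $\Lambda_j$ are Lipschitz sets with pairwise disjoint boundaries. On $\Gamma:=\bigcup_j\partial\Lambda_j$ we give $\varphi$ the smaller of its two one-sided limits. This makes $\varphi$ lower semicontinuous and does not affect $F$.

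A \emph{competitor} for $\varphi$ is a psh function $v$ on $\C^d$ such that $v-h$ is bounded above and $v\le\varphi$ on $\R^d$. Define
\begin{equation}
V_\varphi:=\sup\{v:\ v\text{ is a competitor for }\varphi\},\qquad \mu_\varphi:=\MA(V_\varphi).
\end{equation}
We shall see that $V_\varphi$ is continuous and psh, and that $\mu_\varphi$ is carried by $\R^d$.

\subsection{An integral representation for the limit of $F$}
\begin{theorem}\label{thm:F}
Let $d\ge1$, let $\Omega$ be a convex body and let $\varphi$ be a compactly supported weight. As $r\to+\infty$,
\begin{equation}\label{eq:Flimit}
\log F(r,\varphi)=-2r^{d+1}\int_0^1\Big(\int\varphi\,d\mu_{s\varphi}\Big)ds+o(r^{d+1}).
\end{equation}
\end{theorem}

\subsection{Large gap asymptotics and further applications}
Fix a Lipschitz set $\Lambda$. Write $V_t$ and $\mu_t$ for the objects attached to the weight $t\chi_\Lambda$, and set
\begin{equation}
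\nu(t):=\mu_t(\Lambda)\quad(t\ge0),\qquad \nu(t):=\mu_t(\overline\Lambda)\quad(t<0).
\end{equation}
Let $V_\Lambda$ be the supremum of all psh functions $v$ such that $v-h$ is bounded above and $v\le0$ on $\R^d\setminus\Lambda$. Let $\cU$ be the set of real $u\in C_c(\C^d)$ for which $h+u$ is psh. The \emph{energy} of $u\in\cU$ is
\begin{equation}\label{eq:energy}
\cE(u):=\frac1{(d+1)!}\sum_{j=0}^d\int_{\C^d}u\,(dd^c(h+u))^j\wedge(dd^ch)^{d-j}.
\end{equation}

\begin{theorem}\label{thm:gap}
Let $d\ge1$, let $\Omega$ be a convex body and let $\Lambda$ be a Lipschitz set. The function $\nu$ is continuous and non-increasing, vanishes for large $t$, and satisfies $\nu(0)=\rho|\Lambda|$. As $r\to+\infty$,
\begin{equation}\label{eq:gap}
\log\mathbb P(N(r\Lambda)=0)=-\kappa(\Lambda,\Omega)\,r^{d+1}+o(r^{d+1}),
\end{equation}
where
\begin{equation}\label{eq:kappa}
\kappa(\Lambda,\Omega)=2\int_0^\infty\nu(t)\,dt=2\sup\{\cE(u):\ u\in\cU,\ u\le0\text{ on }\R^d\setminus\Lambda\}\in(0,\infty).
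\end{equation}
Moreover,
\begin{equation}\label{eq:bounds}
\frac{2\rho}{d+1}\int_\Lambda V_\Lambda\,dx\le\kappa(\Lambda,\Omega)\le\frac{2d\rho}{d+1}\int_\Lambda V_\Lambda\,dx.
\end{equation}
\end{theorem}
For $d=1$ the two bounds in \eqref{eq:bounds} coincide. For instance, $\Lambda=(-1,1)$ and $\Omega=[-1,1]$ give $V_\Lambda(x)=\sqrt{1-x^2}$ on $\Lambda$ and Dyson's value $\kappa=1/2$. Our next result bounds $\kappa$ sharply by elementary quantities for the Fermi-sphere process.

\begin{theorem}\label{thm:iso}
Let $d\ge2$ and let $\Omega$ be the closed unit ball. For every Lipschitz set $\Lambda$,
\begin{equation}\label{eq:iso}
\kappa(\Lambda,\Omega)\le\frac1{4d(d+1)(2\pi)^{d-1}}\iint_{\Lambda\times\Lambda}\frac{dx\,dx'}{|x-x'|^{d-1}}\le\frac2{(d+1)^2\,d!}\Big(\frac{|\Lambda|}{\omega_d}\Big)^{1+1/d}.
\end{equation}
Both inequalities are equalities if $\Lambda$ is a ball. Otherwise the second one is strict.
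\end{theorem}
Thus a large ball is less likely to be empty than any other fixed shape dilated to the same volume, by a factor at least $e^{cr^{d+1}}$. The value for the ball, $1/9$ for $d=2$ and $1/48$ for $d=3$, agrees with \cite{GLS}. Our proof does not use that computation.

We turn to two applications. Let $1>\lambda_1(r)\ge\lambda_2(r)\ge\dots>0$ be the non-zero eigenvalues of $\chi_\Lambda P_r\chi_\Lambda$. Theorem \ref{thm:F} with $\varphi=t\chi_\Lambda$ says that, for every $t\in\R$,
\begin{equation}\label{eq:one}
-\frac1{2r^{d+1}}\log\mathbb E\,e^{-2rtN(r\Lambda)}=-\frac1{2r^{d+1}}\sum_n\log\big(1-\lambda_n+\lambda_ne^{-2rt}\big)\longrightarrow\int_0^t\nu(s)\,ds.
\end{equation}

\begin{corollary}\label{cor:weyl}
For every $t\in\R$,
\[
\lim_{r\to+\infty}r^{-d}\,\#\Big\{n:\ \frac{\lambda_n(r)}{1-\lambda_n(r)}>e^{2rt}\Big\}=\nu(t).
\]
In particular, for $t>0$, the number of eigenvalues in $(e^{-2rt},1-e^{-2rt})$ is $(\nu(-t)-\nu(t))r^d+o(r^d)$.
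\end{corollary}
\begin{proof}
Write $\lambda_n/(1-\lambda_n)=e^{2r\tau_n}$ and $S_r(t)=\sum_n(1+e^{2r(t-\tau_n)})^{-1}$. The left side of \eqref{eq:one} is concave in $t$ with derivative $r^{-d}S_r(t)$, and its limit is $C^1$. Hence $r^{-d}S_r(t)\to\nu(t)$. For $\eta>0$, a termwise comparison gives
\[
S_r(t+\eta)-2e^{-2r\eta}S_r(t)\le\#\{n:\tau_n>t\}\le(1+e^{-2r\eta})S_r(t-\eta).
\]
Both claims follow from the continuity of $\nu$.
\end{proof}

\begin{corollary}
The variables $r^{-d}N(r\Lambda)$ satisfy a large deviation principle with speed $r^{d+1}$ and good rate function
\[
I(a)=2\sup_{t\in\R}\Big(\int_0^t\nu(s)\,ds-at\Big).
\]
Moreover $I(0)=\kappa(\Lambda,\Omega)$.
\end{corollary}
\begin{proof}
The limit in \eqref{eq:one} is finite and differentiable on $\R$, so the G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ} applies. The value at $0$ follows from \eqref{eq:kappa}.
\end{proof}

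\begin{remark}
The eigenvalues $\lambda_n(r)$ do not change when $\Lambda$ and $\Omega$ are interchanged. Hence \eqref{eq:gap} and both corollaries also cover a convex $\Lambda$ and a non-convex Lipschitz Fermi sea, with the two sets interchanged in the formulae. We do not treat the case where neither set is convex, nor the lower order terms.
\end{remark}

\paragraph{Outline of the paper.}
Section \ref{sec:diff} relates the derivative of $\log F$ to the density of a tilted process. Section \ref{sec:env} collects the properties of $V_\varphi$ and $\cE$. The asymptotics of the density are found in Section \ref{sec:asy}, and the three theorems are proved in Section \ref{sec:proofs}. Translating $\Omega$ leaves $\mathcal X$ unchanged, and adds to $h$ and $V_\varphi$ the same linear function of $y$. We therefore assume that $0$ is an interior point of $\Omega$.

\section{A differential identity for $F$}\label{sec:diff}
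Put $\cL_r(\varphi):=-\frac1{2r^{d+1}}\log F(r,\varphi)$. By \eqref{eq:F} and H\"older's inequality, $\cL_r$ is non-decreasing and concave in $\varphi$, and $\cL_r(0)=0$. Define
\begin{equation}\label{eq:B}
B_{r,\varphi}(x):=\sup\Big\{|f(x)|^2e^{-2r\varphi(x)}:\ f\in PW_r,\ \int_{\R^d}|f|^2e^{-2r\varphi}\le1\Big\}.
\end{equation}

\begin{proposition}\label{prop:diff}
For real, bounded, measurable, compactly supported $\varphi$ and $\psi$,
\begin{equation}\label{eq:diff}
\frac d{ds}\cL_r(\varphi+s\psi)\Big|_{s=0}=r^{-d}\int\psi\,B_{r,\varphi}\,dx.
\end{equation}
\end{proposition}
\begin{proof}
Let $K_x\in PW_r$ be the reproducing kernel, so that $f(x)=\langle f,K_x\rangle$ and $\|K_x\|^2=\rho r^d$. If $g$ is bounded with compact support, then $P_rgP_r=\int g(x)\langle\cdot,K_x\rangle K_x\,dx$, and the integral converges in trace norm. The operator $A=P_re^{-2r\varphi}P_r$ is positive and invertible on $PW_r$. Jacobi's formula gives
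\[
\frac d{ds}\log F(r,\varphi+s\psi)\Big|_{s=0}=-2r\int\psi(x)e^{-2r\varphi(x)}\langle A^{-1}K_x,K_x\rangle\,dx.
\]
Finally, $\langle A^{-1}K_x,K_x\rangle=\sup_{f\ne0}|f(x)|^2/\langle Af,f\rangle$ by the Cauchy--Schwarz inequality.
\end{proof}

\section{The extremal function and the energy}\label{sec:env}
\subsection{Regularity of $V_\varphi$}
Let $v$ be a competitor for a weight $\varphi$, and fix $x,y\in\R^d$. The function $\zeta\mapsto v(x+\zeta y)-h(iy)\im\zeta$ is subharmonic and bounded above in the upper half-plane. By the Phragm\'en--Lindel\"of principle, $v\le h+\sup\varphi$. Since $h+\inf\varphi$ is a competitor, we get
\begin{equation}\label{eq:PL}
h+\inf\varphi\le V_\varphi\le h+\sup\varphi.
\end{equation}

\begin{lemma}\label{lem:reg}
Let $\varphi$ be a weight and $M=\sup|\varphi|$. For every $\eta>0$ there is $\delta>0$ with the following property. Suppose that $v$ is psh, $v\le h+M$ on $\C^d$, and $v\le\varphi$ at all real points at distance at least $\delta$ from $\Gamma$. Then
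\[
v(z)\le\varphi(x)+\eta\qquad\text{whenever }x\in\R^d,\ z\in\C^d,\ |z-x|\le\delta.
\]
\end{lemma}
\begin{proof}
By our convention on $\Gamma$, it suffices to treat $x\notin\Gamma$ and $|z-x|\le2\delta$. The Lipschitz condition provides constants $C,\ell_0$ and a compact set of invertible real matrices with the following property. For $\ell\le\ell_0$, $\delta\le\ell/C$ and $x\notin\Gamma$, there are a matrix $A$ in this set and a point $x'$ with $|x'-x|\le C\delta$ such that $x'+\ell A[0,1]^d$ lies in the same component of $\R^d\setminus\Gamma$ as $x$, at distance at least $\delta$ from $\Gamma$. Indeed, near $\Gamma$ one moves $x$ vertically away from the graph and uses a narrow vertical cone.

Fix $\ell$ so small that $\varphi\le\varphi(x)+\eta/2$ on all these parallelepipeds. The function
\[
\tilde v(\zeta)=v(x'+\ell A\zeta)-\varphi(x)-\eta/2
\]
is non-positive on $[0,1]^d$. On the polydisc of radius $2$ it is bounded above by a constant $M'>0$ independent of $x$, $v$ and $\delta$. In the slit disc $\{|\zeta_1|<2\}\setminus[0,1]$, the harmonic measure of the circle is at most $C'|\zeta_1|^{1/2}$. Applying the two-constants theorem to each variable in turn, we obtain $\tilde v(\zeta)\le C'M'\sum_j|\zeta_j|^{1/2}$. The point $z$ corresponds to $|\zeta|=O(\delta/\ell)$, so it remains to take $\delta$ small.
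\end{proof}

\begin{proposition}\label{prop:V}
Let $\varphi$ be a weight.
\begin{itemize}
\item[\rm(a)] $V_\varphi$ is uniformly continuous and is a competitor for $\varphi$.
\item[\rm(b)] $\mu_\varphi$ is carried by the contact set $\{x\in\R^d:V_\varphi(x)=\varphi(x)\}$.
\item[\rm(c)] Put $\varphi_n^-(x)=\inf_{x'}(\varphi(x')+n|x-x'|)$ and $\varphi_n^+(x)=\sup_{x'}(\varphi(x')-n|x-x'|)$. Then $V_{\varphi_n^\pm}\to V_\varphi$ uniformly as the real parameter $n$ tends to $+\infty$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $\eta$ and $\delta$ be as in Lemma \ref{lem:reg}.

(a) If $v$ is a competitor and $a\in\C^d$ with $|a|\le\delta$, then $v(\cdot+a)-\eta$ is a competitor. Hence $V_\varphi(\cdot+a)\le V_\varphi+\eta$. A continuous supremum of psh functions is psh.

(b) A point outside the contact set is the centre of a small ball $D\subset\C^d$ with $\sup_{\overline D}V_\varphi<\inf_{\overline D\cap\R^d}\varphi$, where the infimum over the empty set is $+\infty$. Replace $V_\varphi$ in $D$ by the solution of $\MA=0$ with the same boundary values \cite{BT76}. The new function is psh and at least $V_\varphi$. By the maximum principle it is still a competitor, so it equals $V_\varphi$. Thus $\mu_\varphi(D)=0$.

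(c) If $n\delta\ge2M$, Lemma \ref{lem:reg} and \eqref{eq:PL} give $V_\varphi(x)\le\varphi(x')+n|x-x'|+\eta$ for all real $x,x'$. Hence $V_\varphi-\eta\le V_{\varphi_n^-}$. For large $n$ we also have $\varphi_n^+\le\varphi+\eta$ at distance at least $\delta$ from $\Gamma$. The lemma then applies to $V_{\varphi_n^+}-\eta$ and shows that $V_{\varphi_n^+}-2\eta$ is a competitor for $\varphi$. Therefore
\[
V_\varphi-\eta\le V_{\varphi_n^-}\le V_{\varphi_n^+}\le V_\varphi+2\eta.\qedhere
\]
\end{proof}

\subsection{Identities for the energy}
For $u,u'\in\cU$ and $0\le j\le d$, put
\[
e_j(u',u)=\frac1{d!}\int(u'-u)\,(dd^c(h+u'))^j\wedge(dd^c(h+u))^{d-j}.
\]
The following facts are standard; compare \cite{BB}. We have
\begin{equation}\label{eq:cocycle}
\cE(u')-\cE(u)=\frac1{d+1}\sum_{j=0}^de_j(u',u),\qquad e_0(u',u)\ge e_1(u',u)\ge\dots\ge e_d(u',u),
\end{equation}
and
\begin{equation}\label{eq:mass}
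\MA(h+u)(S)=\MA(h)(S)\qquad\text{for every compact }S\supset\supp u.
\end{equation}
To check them, suppose first that $h,u,u'$ are smooth. Integration by parts shows that the derivative of $\cE$ at $u$ is $\MA(h+u)$. Integrating along the segment from $u$ to $u'$ gives the identity in \eqref{eq:cocycle}. The difference $e_j-e_{j+1}$ is the integral of $d(u'-u)\wedge d^c(u'-u)$ against a positive form, and \eqref{eq:mass} is Stokes' formula. There are no boundary terms because $u$ and $u'$ have compact support. The general case follows by convolving $h,u,u'$ with the same mollifier. In particular,
\begin{equation}\label{eq:concave}
\int(u'-u)\MA(h+u')\le\cE(u')-\cE(u)\le\int(u'-u)\MA(h+u).
\end{equation}

\section{Asymptotic analysis of the density as $r\to+\infty$}\label{sec:asy}
This section is devoted to the following result.
\begin{proposition}\label{prop:density}
For real $\varphi,\psi\in C_c(\R^d)$,
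\[
\lim_{r\to+\infty}r^{-d}\int\psi\,B_{r,\varphi}\,dx=\int\psi\,d\mu_\varphi.
\]
In particular, $\MA(h)=\mu_0$ is the measure $\rho\,dx$ on $\R^d$.
\end{proposition}

\subsection{The periodic model}
We first state the result that we import.

\begin{theorem}[{Berman and Boucksom \cite[Theorems A and B]{BB}}]\label{thm:BB}
Let $\mathcal O$ be a big line bundle on a compact complex manifold $X$, and let $\sigma$ be a probability measure on a non-pluripolar compact set $S\subset X$. Assume the Bernstein--Markov property: for each continuous metric $e^{-\phi}$ on $\mathcal O|_S$, the ratio of the supremum on $S$ to the $L^2(\sigma)$ norm of $|s|e^{-k\phi}$ is $e^{o(k)}$, uniformly in $0\ne s\in H^0(X,\mathcal O^k)$. Let $N_k=\dim H^0(X,\mathcal O^k)$, and let $D_k(\phi)$ be the Gram determinant of a fixed basis for this $L^2$ norm. Then, for a fixed $\phi_0$,
\[
-\frac1{2kN_k}\log\frac{D_k(\phi)}{D_k(\phi_0)}
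\]
converges for every continuous $\phi$. The limit is G\^ateaux differentiable. Its derivative at $\phi$ is the Monge--Amp\`ere measure, normalized to mass one, of the regularized upper envelope of the psh weights on $\mathcal O$ that are at most $\phi$ on $S$.
\end{theorem}

Let $L>0$ and $Q=[-L/2,L/2]^d$. Let $\Delta$ be a convex polytope with non-empty interior and vertices in $\frac{2\pi}L\Z^d$. Denote by $\mathcal T_k$ the span of the functions $e^{i\xi\cdot x}$ with $\xi\in k\Delta\cap\frac{2\pi}L\Z^d$. For a continuous $L\Z^d$-periodic function $\phi$, put
\[
B^\Delta_{k,\phi}(x)=\sup\Big\{|p(x)|^2e^{-2k\phi(x)}:\ p\in\mathcal T_k,\ \int_Q|p|^2e^{-2k\phi}\le1\Big\}.
\]
Let $V_\phi^\Delta$ be the extremal function of $\phi$, with $\Delta$ in place of $\Omega$. It is periodic, because its family of competitors is invariant under $L\Z^d$.

\begin{lemma}\label{lem:torus}
If $\phi_k$ are continuous and periodic, $\phi_k\to\phi$ uniformly, and $\psi$ is continuous with support in the interior of $Q$, then
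\[
k^{-d}\int\psi\,B^\Delta_{k,\phi_k}\,dx\longrightarrow\int\psi\,\MA(V^\Delta_\phi).
\]
\end{lemma}
\begin{proof}
Identify $\C^d/L\Z^d$ with $(\C^*)^d$. Take a smooth projective toric variety $X$ whose fan refines the normal fan of $\Delta$. The polytope defines a big, globally generated line bundle $\mathcal O$ on $X$ with $H^0(X,\mathcal O^k)=\mathcal T_k$; see \cite[Chapters 2 and 3]{Fulton}. The function $h_\Delta$ extends to a continuous weight on $\mathcal O$. Hence the psh weights on $\mathcal O$ correspond to the periodic psh functions $v$ with $v-h_\Delta$ bounded above. Let $S$ be the real torus, which is non-pluripolar, and let $\sigma$ be its Haar measure. The envelope in Theorem \ref{thm:BB} is then $V^\Delta_\phi$. Its Monge--Amp\`ere measure $\MA(V_\phi^\Delta)$ has mass $(L/2\pi)^d|\Delta|=\lim k^{-d}N_k$ per period.

We check the Bernstein--Markov property. Let $p\in\mathcal T_k$, and suppose that $|p|e^{-k\phi}$ attains its maximum $1$ at $x_0$. Then $k^{-1}\log|p|$ is a competitor. By Lemma \ref{lem:reg}, $|p|\le e^{k\eta}|p(x_0)|$ on the complex ball of radius $\delta=\delta(\eta)$ about $x_0$. By Cauchy's estimates, $|p|\ge|p(x_0)|/2$ on the ball of radius $c\delta e^{-k\eta}$. For large $k$ this gives
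\[
\int_Q|p|^2e^{-2k\phi}\ge c_\eta e^{-(d+2)k\eta}.
\]
Since $\eta$ is arbitrary, the property holds.

Now extend $\psi$ periodically, and consider
\[
s\longmapsto-\frac1{2k^{d+1}}\log\frac{D_k(\phi_k+s\psi)}{D_k(0)}.
\]
This function is concave, by Andr\'eief's formula and H\"older's inequality. Its derivative at $0$ is $k^{-d}\int_Q\psi B^\Delta_{k,\phi_k}$, as in Proposition \ref{prop:diff}. Replacing $\phi_k$ by $\phi$ changes it by at most $k^{-d}N_k\sup|\phi_k-\phi|$, which tends to $0$. By Theorem \ref{thm:BB}, it therefore converges pointwise to a function with derivative $\int_Q\psi\MA(V^\Delta_\phi)$ at $0$. Concavity implies the convergence of the derivatives.
\end{proof}

\subsection{Comparison with the periodic model}
Fix $\varphi,\psi$ as in Proposition \ref{prop:density}, with $\psi\ge0$. Let $M=\sup|\varphi|$, and let $S_0$ be the union of the two supports. Put $Q_1=[-1,1]^d$ and choose $a>0$ with $Q_1\subset a\Omega$. For small $\eps>0$, set
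\[
L=\eps^{-2},\qquad G(z)=\prod_{j=1}^d\frac{\sin(\eps z_j)}{\eps z_j},\qquad\gamma(x)=\min\{-\log|G(x)|,1\}\quad(x\in\R^d).
\]
The function $G^k$ has spectrum in $k\eps Q_1$, and $\log|G|\le h_{\eps Q_1}$ on $\C^d$. At real points outside the interior of $Q$ we have $|G|\le2\eps$. We take $\eps$ so small that
\begin{equation}\label{eq:eps}
2\eps\le e^{-2M-2},\qquad S_0\subset\operatorname{int}Q,\qquad|G|=e^{-\gamma}\ \text{ on }S_0.
\end{equation}
Note that $|G|\le e^{-\gamma}$ on $\R^d$ and $\gamma=1$ on $\partial Q$. For $x\in Q$ and $k\ge2$,
\begin{equation}\label{eq:tail}
\sum_{n\in\Z^d\setminus\{0\}}|G(x+Ln)|^k\le(2\eps)^{k-2}\sum_{n\in\Z^d}|G(x+Ln)|^2\le C_\eps(2\eps)^k.
\end{equation}

Let $\Delta_\pm$ be the convex hull of the points of $2\pi\eps^2\Z^d$ in $(1\pm2a\eps)\Omega$. For small $\eps$, the vertices of a lattice cell containing a point $\xi$ lie in $\xi+a\eps\Omega$. Therefore $\Delta_+\supset(1+a\eps)\Omega$ and $\Delta_-\supset(1-3a\eps)\Omega$. With $\beta=4a\eps$, it follows that
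\begin{gather}
\Delta_-+\eps Q_1\subset\Omega,\qquad\Omega+\eps Q_1\subset\Delta_+,\label{eq:incl1}\\
(1-\beta)\Omega+\eps Q_1\subset\Delta_\pm,\qquad(1-\beta)\Delta_\pm+\eps Q_1\subset\Omega.\label{eq:incl2}
\end{gather}
Let $k_+=\lceil r\rceil$ and $k_-=\lfloor r\rfloor$. Denote by $B_r^\pm$ the function $B^{\Delta_\pm}_{k,\phi}$, where $k=k_\pm$ and $\phi$ is the periodic extension of $(r/k)\varphi\mp\gamma$ from $Q$. This extension is continuous.

\begin{lemma}\label{lem:compare}
For fixed $\eps$, as $r\to+\infty$, uniformly on $S_0$,
\[
(1-o(1))B_r^-\le B_{r,\varphi}\le(1+o(1))B_r^++o(1).
\]
\end{lemma}
\begin{proof}
For the lower bound, let $k=k_-$ and let $p$ be a trigonometric polynomial of period $L$ with spectrum in $k\Delta_-$. By \eqref{eq:incl1}, $f=pG^k$ belongs to $PW_r$. Folding the integral onto $Q$ and using \eqref{eq:tail} and \eqref{eq:eps}, we get
\[
\int_{\R^d}|f|^2e^{-2r\varphi}\le\int_Q|p|^2\big(e^{-2r\varphi-2k\gamma}+C_\eps(2\eps)^{2k}\big)\le(1+o(1))\int_Q|p|^2e^{-2r\varphi-2k\gamma}.
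\]
On $S_0$ we have $|f|^2e^{-2r\varphi}=|p|^2e^{-2r\varphi-2k\gamma}$. Taking the supremum over $p$ proves the lower bound.

For the upper bound, let $k=k_+$ and let $f\in PW_r$ satisfy $\int|f|^2e^{-2r\varphi}\le1$. Then $\sup_{\R^d}|f|\le(\rho r^d)^{1/2}e^{rM}$. Put
\[
p(x)=\sum_{n\in\Z^d}(fG^k)(x+Ln).
\]
By Poisson summation and \eqref{eq:incl1}, $p$ is a trigonometric polynomial with spectrum in $k\Delta_+$. On $Q$, \eqref{eq:tail} and \eqref{eq:eps} give
\[
|p-fG^k|\,e^{-r\varphi+k\gamma}\le C_\eps'r^{d/2}e^{2rM+k}(2\eps)^k\le C_\eps'r^{d/2}e^{-k}.
\]
Also $|fG^k|e^{-r\varphi+k\gamma}\le|f|e^{-r\varphi}$ on $Q$, with equality on $S_0$. Hence $\int_Q|p|^2e^{-2r\varphi+2k\gamma}\le1+o(1)$, and on $S_0$
\[
|f|e^{-r\varphi}\le(1+o(1))(B_r^+)^{1/2}+o(1).
\]
The errors do not depend on $f$. Taking the supremum over $f$ and squaring completes the proof.
\end{proof}

\subsection{Removal of the period}
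Let $\phi_\pm$ be the periodic extension of $\varphi\mp\gamma$ from $Q$, and let $V^\pm=V^{\Delta_\pm}_{\phi_\pm}$. Lemmas \ref{lem:torus} and \ref{lem:compare} yield
\begin{equation}\label{eq:sandwich}
\int\psi\MA(V^-)\le\liminf_{r\to+\infty}r^{-d}\!\int\psi B_{r,\varphi}\le\limsup_{r\to+\infty}r^{-d}\!\int\psi B_{r,\varphi}\le\int\psi\MA(V^+).
\end{equation}
We claim that, on $\C^d$ and for either sign,
\begin{align}
(1-\beta)V_\varphi+\log|G|-\beta M&\le V^\pm,\label{eq:env1}\\
(1-\beta)V^\pm+\log|G|-\beta(M+1)&\le V_\varphi.\label{eq:env2}
\end{align}
The left sides are psh, and they have the required growth by \eqref{eq:incl2}. The left side of \eqref{eq:env1} is at most $\varphi-\gamma\le\phi_\pm$ on $Q$, and at most $\log(2\eps)\le-M-1\le\phi_\pm$ on $\R^d\setminus Q$. The left side of \eqref{eq:env2} is at most $\phi_\pm-\gamma\le\varphi$ on $Q$, and at most $M+1+\log(2\eps)\le0=\varphi$ on $\R^d\setminus Q$. So each is a competitor in the problem that defines the right side, and the claim follows.

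As $\eps\to0$, we have $\beta\to0$ and $\log|G|\to0$ locally uniformly on $\C^d$. By \eqref{eq:PL}, the functions $V^\pm$ stay locally uniformly bounded. Thus $V^\pm\to V_\varphi$ locally uniformly, and $\MA(V^\pm)\to\mu_\varphi$ weakly. All these measures are carried by $\R^d$. Both ends of \eqref{eq:sandwich} therefore tend to $\int\psi\,d\mu_\varphi$, and a general $\psi$ follows by linearity. For $\varphi=0$ we have $V_0=h$ and $B_{r,0}=\rho r^d$. This proves Proposition \ref{prop:density}. \qed

\section{Proofs of the main results}\label{sec:proofs}
\subsection{Proof of Theorem \ref{thm:F}}
Suppose first that $\varphi$ is continuous. Integrating \eqref{eq:diff} in the thinning parameter gives
\[
\cL_r(\varphi)=\int_0^1\Big(r^{-d}\int\varphi\,B_{r,s\varphi}\,dx\Big)ds.
\]
By Proposition \ref{prop:density}, the integrand converges to $\int\varphi\,d\mu_{s\varphi}$ for each $s$. By concavity of $\cL_r$, it lies between its values at $s=1$ and $s=0$, which are bounded as $r\to+\infty$. Dominated convergence proves \eqref{eq:Flimit}.

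Now let $\varphi$ be any compactly supported weight. The functions $\varphi_n^\pm$, $n\ge1$, of Proposition \ref{prop:V}(c) are continuous, uniformly bounded and supported in a fixed compact set. They satisfy
\[
\cL_r(\varphi_n^-)\le\cL_r(\varphi)\le\cL_r(\varphi_n^+).
\]
Choose $\theta\in C_c(\C^d)$ equal to $1$ on that compact set. By Proposition \ref{prop:V}(b), for $s>0$,
\begin{equation}\label{eq:contact}
\int\varphi\,d\mu_{s\varphi}=\frac1s\int\theta\,V_{s\varphi}\,d\mu_{s\varphi},
\end{equation}
and the same holds for $\varphi_n^\pm$. Since $s\varphi_n^\pm=(s\varphi)_{sn}^\pm$, Proposition \ref{prop:V}(c) shows that $V_{s\varphi_n^\pm}\to V_{s\varphi}$ uniformly. Hence
\[
\int\varphi_n^\pm\,d\mu_{s\varphi_n^\pm}\longrightarrow\int\varphi\,d\mu_{s\varphi}\qquad(n\to\infty).
\]
These integrals are bounded uniformly in $n$ and $s\in(0,1]$, by \eqref{eq:PL} and the local mass bound. So the two limits $\lim_r\cL_r(\varphi_n^\pm)$ both tend to $\int_0^1\int\varphi\,d\mu_{s\varphi}\,ds$ as $n\to\infty$. This completes the proof. \qed

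\subsection{Proof of Theorem \ref{thm:gap}}
\paragraph{Properties of $\nu$.}
From the definition, $|V_t-V_{t'}|\le|t-t'|$, so $\mu_t$ is weakly continuous in $t$. By \eqref{eq:contact}, $t\nu(t)=\int\theta V_t\,d\mu_t$, so $\nu$ is continuous at every $t\ne0$. Since $\mu_0=\rho\,dx$ gives no mass to $\partial\Lambda$, $\nu$ is also continuous at $0$, and $\nu(0)=\rho|\Lambda|$. The limit in \eqref{eq:one} is concave, so $\nu$ is non-increasing.

Choose $b,R$ with $\Omega\subset\{|\xi_1|\le b\}$ and $\Lambda\subset\{|x_1|<R\}$. Let $v$ be one of the functions in the definition of $V_\Lambda$, and let $x_2,\dots,x_d$ be real. The function
\[
\zeta\longmapsto v(\zeta,x_2,\dots,x_d)-b\re\sqrt{R^2-\zeta^2}
\]
is subharmonic and bounded above in the plane slit along $(-\infty,-R]\cup[R,\infty)$, and it is non-positive on the slits. Hence $v\le bR$ on $\R^d$. Consequently, for $T>bR$, we have $V_T=V_\Lambda$ and the contact set does not meet $\Lambda$. Thus $\nu(T)=0$.

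\paragraph{The gap probability.}
Fuchs \cite{Fuchs} proved that the largest eigenvalue of the operator with kernel $\sin(c(x-x'))/(\pi(x-x'))$ on $(-1,1)$ is $1-(4\sqrt{\pi c}+o(\sqrt c))e^{-2c}$ as $c\to\infty$. We apply this, with $c=bRr$, to the restrictions of $f\in PW_r$ to lines parallel to the first axis. For large $r$ it gives $1-\lambda_1(r)\ge e^{-2bRr}$. Recall that $\mathbb P(N(r\Lambda)=0)=\prod_n(1-\lambda_n)$ and $\sum_n\lambda_n=\rho|\Lambda|r^d$. For $T>bR$ we obtain
\begin{align*}
0&\le\log F(r,T\chi_\Lambda)-\log\mathbb P(N(r\Lambda)=0)\\
&=\sum_n\log\Big(1+\frac{\lambda_ne^{-2rT}}{1-\lambda_n}\Big)\le\rho|\Lambda|r^de^{-2r(T-bR)}.
\end{align*}
Together with \eqref{eq:one}, this proves \eqref{eq:gap} with $\kappa=2\int_0^\infty\nu$. This number is positive because $\nu$ is continuous and $\nu(0)>0$.

\paragraph{The variational formula.}
For $t\ge0$, put $u_t=V_t-h$, so that $0\le u_t\le t$. The function $u_t$ is non-decreasing in $t$. It is also concave in $t$, since convex combinations of competitors are competitors. Hence, for $0<t<t'$,
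\begin{equation}\label{eq:ut}
0\le u_{t'}-u_t\le\frac{t'-t}{t}\,u_t.
\end{equation}
For $y\ne0$, Poisson's inequality in the half-plane $\{x+\zeta y/|y|:\im\zeta>0\}$ gives
\[
u_t(z)\le\frac t\pi\int_\R\frac{|y|\,\chi_\Lambda(x+sy/|y|)}{s^2+|y|^2}\,ds\le\frac{t\operatorname{diam}\Lambda}{\pi\dist(z,\Lambda)}.
\]
Also $u_t=0$ on $\R^d\setminus\Lambda$. So, for $\eps>0$, the set $S_t=\{u_t\ge\eps\}$ is compact and $S_t\cap\R^d\subset\Lambda$.

Put $w_t=(u_t-\eps)_+$. Then $w_t\in\cU$, because $h+w_t=\max(V_t-\eps,h)$. Write $m_t=\MA(h+w_t)$. On the open set $\{u_t>\eps\}$ we have $m_t=\mu_t$. If $t>\eps$, the mass of $m_t$ there equals $\nu(t)$ and is carried by $\{x\in\Lambda:u_t(x)=t\}$. By \eqref{eq:mass}, $m_t(S_{t'})\le\rho|\Lambda|$ for $t'\ge t$.

Let $\eps\le t<t'$, and apply \eqref{eq:concave} to $w_t$ and $w_{t'}$. The difference $w_{t'}-w_t$ is supported in $S_{t'}$ and lies between $0$ and $t'-t$. It is at least $t'-t$ where $u_{t'}=t'$. By \eqref{eq:ut}, it is at most $\eps(t'-t)/t$ where $u_t\le\eps$. Therefore
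\[
(t'-t)\,\nu(t')\le\cE(w_{t'})-\cE(w_t)\le(t'-t)\Big(\nu(t)+\frac{\eps\rho|\Lambda|}t\Big).
\]
Fix $T>bR$ and sum over finer and finer partitions of $[\eps,T]$. Since $w_\eps=0$, we find
\[
0\le\cE(w_T)-\int_\eps^T\nu(t)\,dt\le\eps\rho|\Lambda|\log(T/\eps).
\]
Writing $W_\eps:=w_T=(V_\Lambda-h-\eps)_+$, we conclude that
\begin{equation}\label{eq:Weps}
\kappa(\Lambda,\Omega)=2\lim_{\eps\to0}\cE(W_\eps).
\end{equation}
The function $W_\eps$ is admissible in \eqref{eq:kappa}. Conversely, let $u\in\cU$ be non-positive on $\R^d\setminus\Lambda$. Then $h+u\le V_\Lambda$, so $u-W_\eps\le\eps$. By \eqref{eq:concave} and \eqref{eq:mass},
\[
\cE(u)-\cE(W_\eps)\le\eps\,m_T(\supp u\cup S_T)\le\eps\big(\mu_0(\supp u)+\rho|\Lambda|\big).
\]
Letting $\eps\to0$ proves \eqref{eq:kappa}.

Finally, $m_T$ has no mass on $\{W_\eps>0\}$, because $\nu(T)=0$. Hence
\begin{equation}\label{eq:ed}
e_d(W_\eps,0)=0.
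\end{equation}
By \eqref{eq:cocycle}, the other terms $e_j(W_\eps,0)$ lie between $0$ and $e_0(W_\eps,0)=\rho\int_\Lambda W_\eps\,dx$. With \eqref{eq:Weps}, this gives \eqref{eq:bounds}. \qed

\subsection{Proof of Theorem \ref{thm:iso}}
Now $h=|y|$. We write $\cE_d$ and $\kappa_d(\Lambda)$ to show the dimension, and put
\[
\cJ_d(\Lambda)=\iint_{\Lambda\times\Lambda}|x-x'|^{1-d}\,dx\,dx',\qquad C_d=\frac1{4d(d+1)(2\pi)^{d-1}}.
\]
We prove by induction on $d\ge1$ that
\begin{equation}\label{eq:induction}
\kappa_d(\Lambda)\le C_d\,\cJ_d(\Lambda)\qquad\text{for every Lipschitz set }\Lambda\subset\R^d.
\end{equation}

\paragraph{Dimension one.}
Let $w=W_\eps$ and $\ell=|\Lambda|/2$. The function $w$ has compact support and is a difference of continuous subharmonic functions, so $w\in H^1(\C)$. Integration by parts gives
\[
\cE_1(w)=\frac1\pi\int_\R w\,dx-\frac1{4\pi}\int_\C|\nabla w|^2.
\]
Let $w^*$ be obtained by symmetric decreasing rearrangement of $w$ on each horizontal line. This Steiner symmetrization preserves the first integral and does not increase the second. Moreover, $w^*$ vanishes on $\R\setminus(-\ell,\ell)$.

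Consider $g(z)=\re\sqrt{\ell^2-z^2}-|y|$. It vanishes on $\R\setminus(-\ell,\ell)$ and is $O(1/|z|)$ at infinity. Its Laplacian is a measure on $\R$, equal to $-2\,dx$ on $(-\ell,\ell)$. Thus
\[
\int_\C\nabla w^*\cdot\nabla g=2\int_\R w^*\,dx,\qquad\int_\C|\nabla g|^2=2\int_\R g\,dx=\pi\ell^2.
\]
It follows that
\[
\cE_1(w)\le\frac1{4\pi}\int_\C\big(2\nabla w^*\cdot\nabla g-|\nabla w^*|^2\big)\le\frac1{4\pi}\int_\C|\nabla g|^2=\frac{\ell^2}4.
\]
By \eqref{eq:Weps}, $\kappa_1(\Lambda)\le|\Lambda|^2/8$. This is \eqref{eq:induction} for $d=1$.

\paragraph{Reduction of the dimension.}
Let $d\ge2$. For $\vartheta\in S^{d-1}$ and $s\in\R$, let $\Pi=\{x\in\R^d:\vartheta\cdot x=s\}$, and let $\Pi^\C=\{z:\vartheta\cdot z=s\}$ be its complexification. Write $d\Pi=ds\,d\vartheta$, where $d\vartheta$ is the surface measure. We have
\[
|y|=\frac1{2\omega_{d-1}}\int_{S^{d-1}}|\vartheta\cdot y|\,d\vartheta,\qquad dd^c|\vartheta\cdot y|=\frac1\pi\int_\R[\Pi^\C]\,ds,
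\]
where $[\Pi^\C]$ is the current of integration. Hence
\begin{equation}\label{eq:crofton}
dd^ch=\frac1{2\pi\omega_{d-1}}\int[\Pi^\C]\,d\Pi.
\end{equation}

By \eqref{eq:ed}, the term $j=d$ of $\cE_d(W_\eps)$ in \eqref{eq:energy} vanishes. Each remaining term contains a factor $dd^ch$, which we replace by \eqref{eq:crofton}. This is legitimate when the other $d-1$ potentials are mollified, and one passes to the limit on both sides by uniform convergence and the local mass bound. The restriction of $h$ to $\Pi^\C\simeq\C^{d-1}$ is again $|y|$. We arrive at
\begin{equation}\label{eq:slice}
\cE_d(W_\eps)=\frac1{2\pi(d+1)\omega_{d-1}}\int\cE_{d-1}\big(W_\eps|_{\Pi^\C}\big)\,d\Pi.
\end{equation}

The set $\supp W_\eps\cap\Pi$ is a compact subset of $\Lambda\cap\Pi$. If it is empty, then $\cE_{d-1}(W_\eps|_{\Pi^\C})\le0$ by \eqref{eq:concave}. Otherwise it is contained in a Lipschitz subset $U$ of $\Pi$ with $U\subset\Lambda\cap\Pi$, and $2\cE_{d-1}(W_\eps|_{\Pi^\C})\le\kappa_{d-1}(U)$ by \eqref{eq:kappa}. In both cases the induction hypothesis gives
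\[
2\cE_{d-1}\big(W_\eps|_{\Pi^\C}\big)\le C_{d-1}\,\cJ_{d-1}(\Lambda\cap\Pi).
\]
The Blaschke--Petkantschin formula states that, for $f\ge0$,
\[
\int\Big(\iint_{\Pi\times\Pi}f\Big)d\Pi=(d-1)\omega_{d-1}\iint_{\R^d\times\R^d}\frac{f(x,x')}{|x-x'|}\,dx\,dx'.
\]
Since $C_d=\frac{d-1}{2\pi(d+1)}C_{d-1}$, it yields
\begin{equation}\label{eq:BP}
\frac{C_{d-1}}{2\pi(d+1)\omega_{d-1}}\int\cJ_{d-1}(\Lambda\cap\Pi)\,d\Pi=C_d\,\cJ_d(\Lambda).
\end{equation}
Combining \eqref{eq:Weps}, \eqref{eq:slice} and \eqref{eq:BP} proves \eqref{eq:induction}.

\paragraph{The ball.}
Take $\Lambda=B_d$ in \eqref{eq:BP}. Here $\cJ_{d-1}(B_d\cap\Pi)=(1-s^2)^{d/2}\cJ_{d-1}(B_{d-1})$ for $|s|<1$. We also have $\int_{-1}^1(1-s^2)^{d/2}ds=\omega_{d+1}/\omega_d$ and $\omega_{d+1}=2\pi\omega_{d-1}/(d+1)$. Therefore
\[
C_d\,\cJ_d(B_d)=\frac d{(d+1)^2}\,C_{d-1}\,\cJ_{d-1}(B_{d-1}).
\]
Starting from $C_1\cJ_1(B_1)=1/2$, we get
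\begin{equation}\label{eq:ball}
C_d\,\cJ_d(B_d)=\frac2{(d+1)^2\,d!}.
\end{equation}
The functional $\cJ_d$ is homogeneous of degree $d+1$ under dilations. The second inequality in \eqref{eq:iso} now follows from \eqref{eq:ball} and Riesz's rearrangement inequality. For $d\ge2$ the kernel $|x|^{1-d}$ is strictly decreasing, so equality holds only if $\Lambda$ agrees with a ball up to a null set \cite[Theorems 3.7 and 3.9]{LL}. A Lipschitz set with this property is a ball.

It remains to show that the ball attains the bound. Put $\zeta=z_1^2+\dots+z_d^2-1$ and $v(z)=|\im\sqrt\zeta|$. The function $v$ is psh, because $|\im\sqrt\zeta|$ is subharmonic in $\zeta\in\C$. It vanishes on $\R^d\setminus B_d$, and
\[
2v^2=|\zeta|-\re\zeta\le2|y|^2+2.
\]
Hence $V_{B_d}(x)\ge\sqrt{1-|x|^2}$ on $B_d$. The lower bound in \eqref{eq:bounds} and the identity $\omega_d\omega_{d+1}=2(2\pi)^d/(d+1)!$ give
\[
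\kappa_d(B_d)\ge\frac2{d+1}\cdot\frac{\omega_d}{(2\pi)^d}\cdot\frac{\omega_{d+1}}2=\frac2{(d+1)^2\,d!}.
\]
By \eqref{eq:induction} and \eqref{eq:ball}, this is an equality. Other balls follow by translation and scaling in \eqref{eq:gap}. \qed

\end{document}
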